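# Algebraic cycles for unbalanced triple products and a $p$-adic Gross–Zagier formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach a homologically trivial algebraic cycle to every triple of newforms with trivial characters, unbalanced weights and root number $-1$. We prove that its $p$-adic Abel–Jacobi image is the value of the *balanced* square-root $p$-adic triple product $L$-function at a point outside the range of interpolation. The cycle comes from a Yoshida lift on the Siegel threefold. As an application, one non-zero balanced central value yields the cycles predicted by Beilinson and Bloch for almost all members of a Hida family in a given progression of weights.

## 1. Introduction

Hsieh and Yamana [HY] constructed a four-variable $p$-adic triple product $L$-function by interpolating critical values in the balanced range. On the central hyperplane it is the square of the function of Greenberg–Seveso [GS] and Hsieh [Hs]. This paper determines the geometric meaning of its central values at unbalanced weights.

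Fix a prime $p\ge5$, embeddings of $\overline{\mathbf Q}$ into $\mathbf C$ and $\overline{\mathbf Q}_p$, and a sufficiently large finite extension $L/\mathbf Q_p$. All newforms have trivial character and level prime to $p$.

### 1.1. Galois representations and root numbers

Let $f_i$ ($i=1,2,3$) be a newform of weight $k_i=r_i+2$, with cohomological Galois representation $V_i$. Put
$$c=\tfrac12(k_1+k_2+k_3-2),\qquad V=V_1\otimes V_2\otimes V_3(c).$$
The weights are *balanced* if each is smaller than the sum of the other two. Let $\Sigma$ be the set of finite primes at which the local root number of $V$ is $-1$. The global root number is $-(-1)^{\#\Sigma}$ for balanced weights and $(-1)^{\#\Sigma}$ otherwise.

If $\#\Sigma$ is even, the forced central zeros occur in the balanced range, where one has the diagonal cycles of Gross, Kudla and Schoen. For $\Sigma=\emptyset$ their $p$-adic Gross–Zagier formula is due to Darmon and Rotger [DR].

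We treat the *definite case*, where $\#\Sigma$ is odd. This is the case in which the function of [HY] can be non-zero on the central hyperplane. Now $L(V,0)=0$ for all unbalanced weights, and the Beilinson–Bloch conjecture asks for a cycle. Loeffler and Zerbes [LZ1, §1.1] raise this problem and record that no construction is known to them.

### 1.2. Periods and the modified Euler factor

Let $D$ be the quaternion algebra ramified at $\Sigma\cup\{\infty\}$, and let $\varphi_i$ be a Jacquet–Langlands lift of $f_i$ to $D^\times$, spherical at $p$. For balanced weights one has the trilinear period $I(\varphi_1,\varphi_2,\varphi_3)$, whose square is essentially $L(V,0)$.

Let $\alpha_i,\beta_i$ be the roots of the Hecke polynomial of $f_i$ at $p$, with $\alpha_i$ a unit when $f_i$ is ordinary. If $f_2$ and $f_3$ are ordinary, we define in §2 a $p$-adic period $I_p(\varphi_1,\varphi_2,\varphi_3)$. It equals $I$ for balanced weights, and it also makes sense for $k_1\ge k_2+k_3$.

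If $f_1$ is ordinary too, the square-root $p$-adic $L$-function takes the value $\Theta=\mathcal E\cdot I_p$ at $(\varphi_1,\varphi_2,\varphi_3)$, where
$$\mathcal E=\Big(1-\frac{\beta_1\beta_2\beta_3}{p^c}\Big)\Big(1-\frac{\alpha_1\beta_2\beta_3}{p^c}\Big)\Big(1-\frac{\beta_1\alpha_2\beta_3}{p^c}\Big)\Big(1-\frac{\beta_1\beta_2\alpha_3}{p^c}\Big).$$
No factor of $\mathcal E$ vanishes, by Deligne's bound.

### 1.3. Statement of the main result

Let $\omega_i\in\mathrm{Fil}^{k_i-1}D_{\rm cris}(V_i)$ be the class of $f_i$. For $i=2,3$, let $\eta_i$ be the linear form on $D_{\rm cris}(V_i)$ that kills the unit root line and sends $\omega_i$ to $1$.

**Theorem A.** *Suppose that $k_1=k_2+k_3+2t$ with $t\ge0$, and that $V$ has root number $-1$. There is a homologically trivial cycle on a product of Kuga varieties over $\mathbf Q$ whose Abel–Jacobi image has a component $\kappa\in H^1_f(\mathbf Q,V)$ with the following property. If $f_2$ and $f_3$ are ordinary at $p$, then*
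$$\log_p(\kappa)(\omega_1\otimes\eta_2\otimes\eta_3)=\pm\,t!\cdot I^{\rm aux}\cdot I_p(\varphi_1,\varphi_2,\varphi_3).$$
*Here $I^{\rm aux}\in\overline{\mathbf Q}^\times$ is the trilinear period of an auxiliary balanced triple. In particular, if $f_1$ is also ordinary, then*
$$\Theta(\varphi_1,\varphi_2,\varphi_3)=\pm\frac{\mathcal E}{t!\,I^{\rm aux}}\cdot\log_p(\kappa)(\omega_1\otimes\eta_2\otimes\eta_3).$$

The tame levels are arbitrary, and nothing is assumed about residual representations. When the $\varphi_i$ are algebraic, the projection defining $\kappa$ is normalized by algebraic Fourier coefficients, so no $p$-adic period enters its definition.

### 1.4. Application to the Beilinson–Bloch conjecture

**Theorem B.** *Let $f_1,f_2,f_3$ be ordinary, of balanced weights, with $L(V,0)\neq0$. Let $f$ run over the newforms of weight $k\equiv k_1 \pmod{2(p-1)}$ in the Hida family of $f_1$. Write $V_{(f)}$ for the representation attached to $(f,f_2,f_3)$.*

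1. *For all but finitely many $f$, the root number of $V_{(f)}$ is $-1$, and Theorem A gives a non-zero class $\kappa\in H^1_f(\mathbf Q,V_{(f)})$.*
2. *If moreover $H^1_f(\mathbf Q,V)=0$, then $H^1_f(\mathbf Q,V_{(f)})=L\cdot\kappa$ for all but finitely many $f$.*

For example, (1) applies to any three elliptic curves with good ordinary reduction at $p$ and $L(E_1\times E_2\times E_3,2)\ne0$. The next result has no hypothesis on $L$-values.

**Theorem C.** *Let $f_2,f_3$ be ordinary newforms that are both square-integrable at some finite prime. There is an integer $N$ such that, for infinitely many weights $k_1$, some newform $f_1$ of weight $k_1$ and level dividing $N$ gives root number $-1$ and $\kappa\neq0$.*

Our cycles lie on open Kuga varieties over the Siegel threefold and over a product of modular curves. Moving them to a product of three Kuga–Sato varieties would need a case of the Tate conjecture. We do not compute their heights or interpolate them in families.

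### 1.5. The construction

We choose an auxiliary newform $f_0$ of weight $k_2+k_3-2$, and let $F$ be a Yoshida lift of $(f_1,f_0)$ built from $D$. The class of $F$ lies in a copy of $V_1$ in the cohomology of the Siegel threefold. Cohomology relative to the product of two modular curves then gives an extension of $V_1$ by a twist of $V_2\otimes V_3$.

Its logarithm is computed by restricting an overconvergent primitive of $F$ and applying the ordinary projector. As in [HY], that projector makes the diagonal entries of the Fourier index tend to zero. For a theta series, this forces the quaternions in the sum to tend to matrices of rank one. The sum then factors into two trilinear periods, one $p$-adic and one classical.

The underlying Gan–Gross–Prasad cycle is studied in [LZ1], and its regulator against a different de Rham class in [LZ2]. The paper [LZ1] also reports forthcoming work of Bertolini, Seveso and Venerucci on the holomorphic reciprocity law for $\mathrm{GSp}_4\times\mathrm{GL}_2\times\mathrm{GL}_2$. We recall that [DH] mentions work in progress of these authors with Andreatta, using endoscopic lifts in weight $(2,1,1)$. We have not seen that work, and we claim no priority for the idea of using endoscopy.

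Our factorization is a $p$-adic analogue of the one in [BFS]; see [BRS] for related factorization problems. The use of overconvergent primitives follows [Bes], [BDP] and [DR].

In §2 we compute on the tree of $\mathrm{GL}_2(\mathbf Q_p)$, and in §3 we treat the Yoshida lift. The class $\kappa$ is defined in §4. Theorem A is proved in §5, and Theorems B and C in §6.

### Notation

Write $[u,u']=\det(u,u')$ for column vectors. For even $r$, the pairing on $\mathrm{Sym}^rL^2$ is given by $\langle u^r,u'^r\rangle=[u,u']^r$. The matrix $u\otimes w$ is the map $z\mapsto[w,z]u$. The main involution is $v\mapsto\bar v$. For ordinary $f_i$ put
$$E_i(X)=1-\frac{\beta_i}{p\alpha_i}X.$$

## 2. Computation of the $p$-adic trilinear period

### 2.1. Quaternionic forms

In §§2–5, $D$ is any definite quaternion algebra split at $p$. Fix an embedding $D\subset M_2(\overline{\mathbf Q}\cap\mathbf Q_p)$ and a maximal order $R$ with $R_p=M_2(\mathbf Z_p)$.

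Let $K=\prod K_q\subset\widehat R^\times$ be open, with $K\supset\widehat{\mathbf Z}^\times$ and $K_p=\mathrm{GL}_2(\mathbf Z_p)$. We take $K$ so small that every point of $\mathcal X=\widehat D^\times/K$ has stabilizer $\{\pm1\}$ in $D^\times$. Shrinking $K$ multiplies all the periods below by the index.

For $x\in\mathcal X$, let $|x|\in\mathbf Q_{>0}$ generate $\mathrm{Nrd}(x)\widehat{\mathbf Z}$, and put $\Lambda_x=x_p\mathbf Z_p^2$. Points with a given prime-to-$p$ component are identified with lattices in $\mathbf Q_p^2$. For two such points we write $x'<x$ if $\Lambda_{x'}\subset\Lambda_x$ has index $p$, and we call $(x,x')$ an *edge*.

By the norm theorem and weak approximation, each class in $D^\times\backslash\mathcal X$ has a representative with $|x|=1$ and $x_p=1$. We call such representatives *normalized*. The symbol $\sum_{[x]}$ denotes a sum over classes.

A *form of degree $r$* is a map $\varphi:\mathcal X\to\mathrm{Sym}^rL^2$ with $\varphi(\gamma x)=\gamma\varphi(x)$ for $\gamma\in D^\times$. The pairing
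$$(\varphi,\psi)=\sum_{[x]}|x|^{-r}\langle\varphi(x),\psi(x)\rangle$$
is perfect, and the unramified Hecke operators are self-adjoint. For a newform $f$ of weight $r+2$, let $\mathcal A(f)$ be its eigenspace. Every $\varphi\in\mathcal A(f)$ satisfies
$$\sum_{x'<x}\varphi(x')=a_p(f)\varphi(x),\qquad\varphi(px)=p^r\varphi(x).\tag{2.1}$$

### 2.2. Measures

Suppose that $f$ is ordinary, with roots $\alpha,\beta$. On functions of edges put
$$(U\phi)(x,x')=\sum_{x''<x',\ x''\ne px}\phi(x',x'').$$
By (2.1), the function $\varphi^\alpha(x,x')=\varphi(x')-\beta p^{-1}\varphi(x)$ satisfies $U\varphi^\alpha=\alpha\varphi^\alpha$.

A non-backtracking path $x=x_0>x_1>\dots>x_d$ determines a *disc of depth $d$*. This is the set $B=\Lambda_{x_d}\smallsetminus p\Lambda_{x_{d-1}}$ of primitive vectors of $\Lambda_x$. Set
$$\int_Bu^r\,d\mu_\varphi(x)=\alpha^{-d}\varphi^\alpha(x_{d-1},x_d).\tag{2.2}$$
The eigenvalue relation makes (2.2) additive in $B$.

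The right side lies in $C\cdot\mathrm{Sym}^r\Lambda_{x_d}\otimes\mathcal O_L$ for a fixed constant $C$. In a suitable basis of $\Lambda_{x_d}$ we have $B=\mathbf Z_p^\times\times\mathbf Z_p$. Hence (2.2) extends to a bounded functional on the continuous functions of primitive vectors that are homogeneous of degree $r$ under $\mathbf Z_p^\times$.

The definition gives
$$\mu_\varphi(\gamma x)=\gamma_*\mu_\varphi(x),\qquad \mu_\varphi(x')=\alpha\,\mu_\varphi(x)\ \text{ on }\Lambda_{x'}\smallsetminus p\Lambda_x\quad(x'<x),\tag{2.3}$$
$$\int u^r\,d\mu_\varphi(x)=\Big(1-\frac{\beta}{p\alpha}\Big)\varphi(x).\tag{2.4}$$

### 2.3. A generating series

Let $\varphi_i\in\mathcal A(f_i)$, with $f_2,f_3$ ordinary and $r_1\ge|r_2-r_3|$. Write $\mu_i=\mu_{\varphi_i}$, and put
$$s=c-2,\qquad \nu=\tfrac12(r_1-r_2-r_3),\qquad \mathsf k(a;u_2,u_3)=[u_2,u_3]^{-\nu}\langle a,u_2^{r_2+\nu}u_3^{r_3+\nu}\rangle.$$
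The kernel $\mathsf k$ is homogeneous of degree $r_i$ in $u_i$. It is a polynomial for $\nu\le0$, which is the balanced case. In that case we define
$$I(\varphi_1,\varphi_2,\varphi_3)=\sum_{[x]}|x|^{-s}\,\mathsf k(\varphi_1(x);u_2,u_3)\big|_{u_i^{r_i}=\varphi_i(x)}.$$

For any $\nu$ and any $d\ge0$, put
$$J_d=\sum_{[x]}|x|^{-s}\iint_{\mathrm{ord}_p([u_2,u_3]/|x|)=d}\mathsf k(\varphi_1(x);u_2,u_3)\,d\mu_2(x)\,d\mu_3(x),$$
and let $J(X)=\sum_dJ_dX^d$.

**Proposition 2.1.** *We have*
$$J(X)=\frac{E_2(X)E_3(X)}{(1-\alpha_1\beta_2\beta_3p^{-c}X)(1-\beta_1\beta_2\beta_3p^{-c}X)}\,J_0.$$
*Put $I_p=J(1)/(E_2(1)E_3(1))$. If $\nu\le0$, then $I_p=I$.*

*Proof.* The integral $J_0$ runs over bases $(u_2,u_3)$ of $\Lambda_x$. Let $H_2$ be the same expression with $\varphi_1$ evaluated at the lattice $\langle p^{-1}u_2,u_3\rangle$. Define $H_3$ symmetrically.

Group $H_2$ according to the edge from this larger lattice to $\Lambda_x$, and take the larger lattice as the base point. By (2.3), $\mu_3$ acquires the factor $\alpha_3$. The substitution $u_2=pu_2'$ contributes $p^{r_2}/\alpha_2$, and the norm contributes $p^{-s}$. Thus
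$$H_2=p^{-s-1}\beta_2\alpha_3J_0,\qquad H_3=p^{-s-1}\alpha_2\beta_3J_0.\tag{2.5}$$

In $J_d$, take the lattice $\Lambda=\langle u_2,u_3\rangle$ as the base point. By (2.3),
$$J_d=\Big(\frac{p^s}{\alpha_2\alpha_3}\Big)^dB_d.$$
Here $B_d$ is obtained from $J_0$ by summing $\varphi_1$ over the lattices that contain $\Lambda$ with cyclic quotient of order $p^d$, and in which $u_2$ and $u_3$ remain primitive. These are the lattices whose first step from $\Lambda$ is neither $\langle p^{-1}u_2,u_3\rangle$ nor $\langle u_2,p^{-1}u_3\rangle$.

Put $a'=p^{-r_1}a_p(f_1)$. Then (2.1) gives
$$B_1=a'B_0-H_2-H_3,\qquad B_2=a'B_1-(p-1)p^{-r_1}B_0,$$
$$B_{d+1}=a'B_d-p^{1-r_1}B_{d-1}\qquad(d\ge2).$$
Together with (2.5), this yields
$$(1-a'Y+p^{1-r_1}Y^2)\sum_dB_dY^d=(1-p^{-s-1}\beta_2\alpha_3Y)(1-p^{-s-1}\alpha_2\beta_3Y)J_0.$$
Substituting $Y=p^sX/(\alpha_2\alpha_3)$ proves the first assertion.

Now let $\nu\le0$, and define $R_d$ like $J_d$ with the condition $\mathrm{ord}_p\ge d$. For $d\ge1$, group the discs of depth $d$ according to their last edge. This shows that $(p^s/\alpha_2\alpha_3)^{-d}R_d$ satisfies the same recurrence for $d\ge2$.

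Hence $R(X)=\sum R_dX^d$ is rational and regular at $X=1$. Since $J_d=R_d-R_{d+1}$, we get $J(1)=R_0$. By (2.4), $R_0=E_2(1)E_3(1)I$. ∎

### 2.4. The square-root $p$-adic $L$-function

Suppose that $f_1$ is also ordinary. Put
$$\Theta=\sum_{[x]}|x|^{-s}\iiint[u_1,u_2]^{r_2+\nu}[u_1,u_3]^{r_3+\nu}[u_2,u_3]^{-\nu}\,d\mu_1(x)\,d\mu_2(x)\,d\mu_3(x).\tag{2.6}$$
The integral runs over triples of which any two members form a basis of $\Lambda_x$.

For normalized $x$ the three determinants are units. So (2.6) makes sense for Hida families, and it is the function of [GS]. For the test vectors of [Hs], its square is the central restriction of the function of [HY], up to normalizing factors; see [Hs, Theorem 7.1] and [HY, §8.5]. Our proofs use only (2.6).

**Proposition 2.2.** $\Theta=\mathcal E\cdot I_p$.

*Proof.* Fix a basis $(u_2,u_3)$ of $\Lambda_x$. Let $x_2,x_3<x$ correspond to $\langle u_2,pu_3\rangle$ and $\langle pu_2,u_3\rangle$. By (2.2) and (2.4), the integral of $u_1^{r_1}$ over the allowed set is
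$$\Big(1+\frac{\beta_1}{p\alpha_1}\Big)\varphi_1(x)-\alpha_1^{-1}\big(\varphi_1(x_2)+\varphi_1(x_3)\big).$$
Therefore, by (2.5),
$$\Theta=\Big(1+\frac{\beta_1}{p\alpha_1}\Big)J_0-\frac{p^{r_1}}{\alpha_1}(H_2+H_3)=\Big(1-\frac{\beta_1\beta_2\alpha_3}{p^c}\Big)\Big(1-\frac{\beta_1\alpha_2\beta_3}{p^c}\Big)J_0.$$
Now apply Proposition 2.1. ∎

## 3. The Yoshida lift and its ordinary projection

In §§3–5 we assume that $\nu=t+1\ge1$ and that the $\varphi_i$ are non-zero. Put $r_0=r_2+r_3$. The constructions of §§3.1, 3.2 and 4 do not use ordinarity.

### 3.1. The auxiliary data

**Lemma 3.1.** *After shrinking $K$ away from $p$, there are a newform $f_0$ of weight $r_0+2$ and $\overline{\mathbf Q}$-valued forms $\varphi_0\in\mathcal A(f_0)$, $\psi_2\in\mathcal A(f_2)$, $\psi_3\in\mathcal A(f_3)$ such that*
$$I^{\rm aux}:=I(\varphi_0,\psi_2,\psi_3)=(\varphi_0,\psi_2\psi_3)\ne0.$$

*Proof.* By weak approximation, a non-zero form has a prime-to-$p$ translate that is non-zero at any given point.

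If $r_0>0$, choose $\psi_2(1)\ne0$ and $\psi_3(1)\neq0$. Then $\psi_2\psi_3\ne0$, and every eigenform of positive degree comes from a newform.

If $r_0=0$, we must also ensure that $\psi_2\psi_3$ does not factor through the norm. Take a split prime $q\ne p$. The local component of $f_2$ at $q$ is infinite-dimensional, so evaluation at $1$ is not an eigenvector of $\mathrm{SL}_2(\mathbf Q_q)$. Hence there are $g\in\mathrm{SL}_2(\mathbf Q_q)$ and $\psi_2$ with $\psi_2(1)=0\ne\psi_2(g)$. Choose $\psi_3$ with $\psi_3(g)\ne0$. ∎

Let $S$ be the set of primes at which $K_q\not\simeq\mathrm{GL}_2(\mathbf Z_q)$, and let $i\in\{2,3\}$. The space $\mathcal A(f_i)$ is an absolutely irreducible module over the Hecke algebra at $S$. By Burnside's theorem, some compactly supported $K_S$-bi-invariant function $\Phi_{i,S}$ on $D_S^\times$ acts on it by
$$\varphi\mapsto\tfrac12(\varphi,\psi_i)\varphi_i.$$
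After a central translation and a rescaling, we may assume that its support lies in $R_S$. Put $\Phi_i=\Phi_{i,S}\otimes\bigotimes_{q\notin S}\mathbf 1_{R_q}$. Let $N\ge5$ be a sufficiently high power of $\prod_{q\in S}q$.

Choose a finite combination $\sum e_mT_m$, with $(m,Np)=1$, whose eigenvalue on $f_i$ is $1$. We require it to kill all other eigensystems in $M_{k_i}(\Gamma_1(N)\cap\Gamma_0(p))$ and in the space of degree $r_i$ forms on edges.

Put $c_i(mm')=e_m$ when $m'$ is the norm of an element of the support of $\Phi_{i,S}$, and put $c_i=0$ otherwise. Define $h_i(\delta)=\Phi_i^p(\delta)\,c_i(|\delta|)$ on the prime-to-$p$ part of $\widehat D^\times$. These data have two properties.

* **(a)** The functional $g\mapsto\sum_m c_i(m)a_m(g)$ on $M_{k_i}(\Gamma_1(N)\cap\Gamma_0(p))$ factors through the $f_i$-isotypic part.
* **(b)** On all forms of degree $r_i$, we have $2h_i\varphi=(\varphi,\psi_i)\varphi_i$. On forms on edges, the image of $h_i$ is spanned by the two pull-backs of $\varphi_i$.

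### 3.2. The Yoshida lift

Let $e_2,e_3$ be a basis of a two-dimensional space. Define $P$, linear in each of its last two arguments, by
$$P(v_2,v_3;u^{r_1},w^{r_0})=[\bar v_2u,\bar v_3u]^\nu\,\big([\bar v_2u,w]\,e_2+[\bar v_3u,w]\,e_3\big)^{\otimes r_0}.$$
This polynomial is pluriharmonic, because the coordinates of $\bar vu$ are linear forms in $v$ that span an isotropic plane.

Write a Fourier index as $T=(m_2,b,m_3)\in\mathbf Z^3$, and put $q^T=q_2^{m_2}\zeta^bq_3^{m_3}$. With normalized representatives, set
$$a(T)=\sum_{[x],[y]}\ \sum_{v_2,v_3\in D}\Phi_2(x^{-1}v_2y)\,\Phi_3(x^{-1}v_3y)\,P(v_2,v_3;\varphi_1(x),\varphi_0(y)).$$
The inner sum is restricted by $\mathrm{Nrd}\,v_i=m_i$ and $\mathrm{Trd}(v_2\bar v_3)=b$.

The series $F=\sum a(T)q^T$ is the theta lift of $\varphi_1\otimes\varphi_0$. We use its standard properties ([Yo], [Ro], [HN, §3]).

* It is a holomorphic cusp form of weight $\mathrm{Sym}^{r_0}\otimes\det^{t+3}$ for the group of matrices congruent to $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$ modulo $N$.
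* It has trivial central character.
* It is a Hecke eigenform outside $N$, with spinor $L$-function $L(f_1,z)L(f_0,z-\nu)$.

Put
$$Q(X)=(X-\alpha_1)(X-\beta_1)(X-p^\nu\alpha_0)(X-p^\nu\beta_0),\qquad \sigma F=p^{k_1-1}\sum_Ta(T)q^{pT}.$$
The operator $U_p:a(T)\mapsto a(pT)$ has characteristic polynomial $Q$ on the Siegel parahoric invariants of the corresponding unramified principal series. So $Q(U_p)F=0$. The roots of $Q$ are permuted by $\gamma\mapsto p^{k_1-1}/\gamma$, and it follows that
$$\text{the coefficient of }q^T\text{ in }Q(\sigma)F\text{ vanishes whenever }p^4\mid T.\tag{3.1}$$

### 3.3. The ordinary limit of the theta kernel

In this subsection we fix $i\in\{2,3\}$ and drop it from the notation. Let $x,y$ be normalized. Let $\Psi$ be a continuous function on the primitive matrices in $M_2(\mathbf Z_p)$, homogeneous of degree $r$ under $\mathbf Z_p^\times$. Put
$$A_j(\Psi)=\sum_vh(x^{-1}vy)\Psi(v),$$
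where $v\in D^\times$ is primitive at $p$ and $\mathrm{ord}_p\mathrm{Nrd}\,v=j$.

**Lemma 3.2.** *We have*
$$\Big(1-\frac\beta\alpha\Big)\lim_{j\to\infty}\alpha^{-j}A_j(\Psi)=\frac1{E(1)}\iint\Psi(u\otimes w)\,d\mu_\varphi(x)(u)\,d\mu_\psi(y)(w).$$

*Proof.* The functionals $A_j$ are uniformly bounded. By density, it suffices to treat the vector-valued function $\Psi(v)=va$, with $a\in\mathrm{Sym}^rL^2$, restricted by two conditions:

* the image of $v$ modulo $p^d$ lies in a given disc $B$ of depth $d$;
* the kernel of $v$ modulo $p^{d'}$ lies in a given disc $B'$ of depth $d'$.

Consider the path from $\Lambda_x$ to $v\Lambda_y$. The first condition says that its $d$-th edge is the last edge $\epsilon$ of the path defining $B$. If $y=y_0>\dots>y_{d'}$ defines $B'$, the second says that its $(j-d'+1)$-st edge is $v\epsilon'$, where $\epsilon'=p^{-d'}(y_{d'},py_{d'-1})$.

Let $\delta$ be the form on edges given by $\delta(\epsilon'')=\sum_{\gamma\epsilon'=\epsilon''}\gamma a$. For large $j$,
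$$A_j(\Psi)=(U^{j-d-d'+1}h\delta)(\epsilon).$$
By (b), $U$ has eigenvalues $\alpha,\beta$ on the image of $h$, and its $\alpha$-eigenline is spanned by $\varphi^\alpha$. Since $\beta/\alpha$ is topologically nilpotent, (2.2) gives
$$\lim_j\alpha^{-j}A_j(\Psi)=C\int_Bu^r\,d\mu_\varphi(x),\tag{3.2}$$
where the scalar $C$ depends only on $(y,B',a)$.

To find $C$, choose $\varphi^*$ with $(\varphi^*,\varphi)=1$. Sum (3.2) over all $B$ of depth one, pair with $\varphi^*(x)$, and sum over $[x]$. By (2.4), the right side becomes $C\,E(1)$.

On the left, substitute $z=v^{-1}x$; this map is two-to-one. The adjoint of $2h$ sends $\varphi^*$ to $\psi$. So we obtain $\lim_j\alpha^{-j}\langle s_j,a\rangle$, where $s_j$ is the sum of $\psi$ over the endpoints of the paths of length $j$ that extend the path of $B'$.

By (2.2), for $j>d'$,
$$\alpha^{-j}(s_j-\beta s_{j-1})=\int_{B'}w^r\,d\mu_\psi(y).$$
Thus $\alpha^{-j}s_j$ tends to $(1-\beta/\alpha)^{-1}$ times this integral. This determines $C$. The lemma follows because $(u\otimes w)a=\langle w^r,a\rangle u^r$. ∎

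### 3.4. The factorization

Let $a^\flat(T)$ be the coefficient of $e_2^{\otimes r_2}\otimes e_3^{\otimes r_3}$ in $a(T)$. For a function $g$ of two non-negative integers, put
$$\mathcal P(g)=\prod_{i=2,3}\Big(1-\frac{\beta_i}{\alpha_i}\Big)\cdot\lim_{j\to\infty}\sum_{m_2,m_3}c_2(m_2)c_3(m_3)\,g(m_2p^{j!},m_3p^{j!})$$
whenever the limit exists. Define
$$S_d(F)=\mathcal P\Big(\sum_{\mathrm{ord}_pb=d}b^{-\nu}a^\flat(\,\cdot\,,b,\,\cdot\,)\Big),\qquad S(F,X)=\sum_dS_d(F)X^d,\qquad\varrho=p^t\beta_2\beta_3.$$

**Proposition 3.3.** *These limits exist. The series $S(F,X)$ is rational and regular at $X=1$, and*
$$S(F,1)=I^{\rm aux}\cdot I_p(\varphi_1,\varphi_2,\varphi_3),\qquad S(Q(\sigma)F,X)=Q(\varrho X)\,S(F,X).$$

*Proof.* The function $b^{-\nu}P^\flat$ is continuous on the compact open set $\mathrm{ord}_pb=d$, and it is homogeneous of degree $r_i$ in $v_i$. Write $v_i=p^{l_i}v_i'$ with $v_i'$ primitive. Only $l_i\le d$ occur, so Lemma 3.2 applies in both variables. The scalar $p^{l_i}$ contributes
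$$(p^{r_i}\alpha_i^{-2}X)^{l_i}=\Big(\frac{\beta_iX}{p\alpha_i}\Big)^{l_i},$$
and summing over $l_i$ gives $E_i(X)^{-1}$.

For $v_i=u_i\otimes w_i$ we have $\bar v_iu=[u,u_i]w_i$ and $b=[u_2,u_3][w_2,w_3]$. Hence
$$b^{-\nu}P^\flat=\mathsf k(\varphi_1(x);u_2,u_3)\cdot\langle\varphi_0(y),w_2^{r_2}w_3^{r_3}\rangle.$$
So the sums over $x$ and $y$ separate. If $J^{\rm aux}$ denotes the series of §2.3 for $(\varphi_0,\psi_2,\psi_3)$, we obtain
$$S(F,X)=\frac{J(X)\,J^{\rm aux}(X)}{E_2(1)E_3(1)E_2(X)E_3(X)}.$$
Proposition 2.1 now gives the first formula.

Lemma 3.2 also applies with $j!$ replaced by $j!-l$ for fixed $l$. Each application of $\sigma$ therefore shifts $d$ by one and multiplies by $p^{k_1-1-\nu}/(\alpha_2\alpha_3)=\varrho$. This gives the second formula. ∎

## 4. The cycle and its Selmer class

### 4.1. The Siegel threefold

Let $Y$ be the moduli scheme over $\mathbf Z[1/N]$ of principally polarized abelian surfaces with an isotropic embedding of $\mu_N^2$. It is smooth, with geometrically connected fibres. Let $Z=Y_1(N)^2$, with $\mu_N$-level structures. The product of two elliptic curves defines $\iota:Z\to Y$.

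Let $\mathscr A\to Y$ be the universal surface and $\mathcal H$ its relative $H^1$. Put
$$n=r_0+2t=k_1-4,\qquad\mathcal V=\mathcal H^{\otimes n}.$$
We use the same notation in every realization. The usual projector $\varepsilon$, built from multiplications by integers on the factors, cuts out $H^i(Y,\mathcal V)$ from $H^{i+n}(\mathscr A^n)$.

Identify $e_2,e_3$ with the canonical differentials at the standard cusp, and put $\mathbf e=e_2\otimes e_3-e_3\otimes e_2$. Then $F$ defines the cuspidal $\mathcal V$-valued form
$$\omega_F=\sum_Ta(T)\otimes\mathbf e^{\otimes t}\,q^T\,\frac{dq_2}{q_2}\wedge\frac{dq_3}{q_3}\wedge\frac{d\zeta}\zeta.$$

We use the following known description of the cohomology. The eigensystem of a Yoshida lift of two cusp forms of different weights is neither Eisenstein nor CAP. It therefore occurs in $H^*(Y,\mathcal V)$ and $H^*_c(Y,\mathcal V)$ only in degree three, and only in the cuspidal part ([Fr], [We1]). A holomorphic member $\Pi$ of its packet contributes $\Pi_f\otimes V_1$ to the cohomology of the tower ([We2, Corollary 4.2 and Theorem 5.2]).

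This has two consequences.

* There is a Hecke operator $\mathsf T$, away from $Np$, that fixes $\omega_F$ and kills $H^i$ and $H^i_c$ for $i\ne3$.
* There is a unique Galois map $\jmath:V_1\to H^3(Y_{\overline{\mathbf Q}},\mathcal V)$ whose de Rham realization sends $\omega_1$ to $[\omega_F]$. It lifts canonically to $H^3_c$.

### 4.2. The projection on $Z$

We have $\iota^*\mathcal H=\mathcal H_2\oplus\mathcal H_3$. Define
$$\mathrm{pr}:\iota^*\mathcal V\to\mathrm{Sym}^{r_2}\mathcal H_2\boxtimes\mathrm{Sym}^{r_3}\mathcal H_3(-t)$$
as follows. Project the first $r_2$ factors to $\mathcal H_2$ and the next $r_3$ factors to $\mathcal H_3$. Contract each of the remaining $t$ pairs by one half of the symplectic form of $\mathcal H_2$.

By (a), there is a Galois map $\lambda_i:H^1(Y_1(N),\mathrm{Sym}^{r_i}\mathcal H_i)\to V_i$ that factors through the $f_i$-isotypic part. Its de Rham realization sends a modular form $g$ to $\sum_m c_i(m)a_m(g)\,\omega_i$. Put
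$$\lambda=(\lambda_2\otimes\lambda_3)\circ\mathrm{pr}:\ H^2(Z,\iota^*\mathcal V)\to M:=V_2\otimes V_3(-t).$$

### 4.3. The class $\kappa$

Pull back along $\iota$ the correspondences that occur in $\mathsf T$. This gives a finite étale cover $Z'\to Z$, a morphism $\iota':Z'\to Y$, and a weighted trace map with $\mathrm{tr}\circ\iota'^*=\iota^*\mathsf T$. Since $Z'$ is an affine surface, relative cohomology gives an exact sequence
$$H^2(Y,\mathcal V)\to H^2(Z',\iota'^*\mathcal V)\xrightarrow{\ \partial\ }H^3(Y,Z';\mathcal V)\to H^3(Y,\mathcal V)\to0.\tag{4.1}$$

The map $\lambda\circ\mathrm{tr}$ kills the image of $H^2(Y,\mathcal V)$, because $\mathsf T$ kills that group. Push (4.1) out by $\lambda\circ\mathrm{tr}$ and pull it back by $\jmath$. The result is an extension
$$0\to M\to\widetilde V\to V_1\to0.$$
As $\mathrm{Hom}(V_1,M)=V$, it defines a class $\kappa\in H^1(\mathbf Q,V)$.

**Lemma 4.1.** *The class $\kappa$ lies in $H^1_f(\mathbf Q,V)$. Up to sign, it is a component of the Abel–Jacobi image of a homologically trivial cycle.*

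*Proof.* Put $W=\iota^*\mathscr A^n$. Apply $\varepsilon$ and $\mathsf T$ to the graph of $W\to\mathscr A^n$, and call the resulting cycle $\Delta$. Its class in continuous étale cohomology is the morphism
$$\iota^*\mathsf T\varepsilon:\ R\Gamma_c(\mathscr A^n_{\overline{\mathbf Q}})\to R\Gamma(W_{\overline{\mathbf Q}})$$
in the derived category of Galois modules.

This morphism vanishes on cohomology, since $\mathsf T$ kills $H^i_c(Y,\mathcal V)$ for $i\ne3$ and $H^3(Z,\iota^*\mathcal V)=0$. So $\Delta$ is homologically trivial. The component of its Abel–Jacobi class in $\mathrm{Ext}^1(H^{n+3}_c(\mathscr A^n),H^{n+2}(W))$ is the extension given by the cone of the morphism. Applying $\jmath$ and $\lambda$ gives $\pm\kappa$.

For $q\ne p$ we have $H^1(\mathbf Q_q,V)=0$, because $V\simeq V^\vee(1)$ is pure of weight $-1$ at $q$.

At $p$, the morphism $\iota'^*\mathscr A^n\to\mathscr A^n$ extends to smooth toroidal compactifications over $\mathbf Z_p$ with relative normal crossing boundaries, for compatible cone decompositions ([FC], [La], [MP]). Hence (4.1) is crystalline. Its $D_{\rm cris}$ is relative de Rham cohomology, with the Frobenius of relative rigid cohomology ([Bei], [Sh]). ∎

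## 5. Computation of the $p$-adic Abel–Jacobi image

Write $\sigma$ for Frobenius, and put $\eta=\eta_2\otimes\eta_3$. On $D_{\rm cris}(M)$ we have $\eta\circ\sigma=\varrho\,\eta$. The number $\varrho$ has weight $n+2$, and the roots of $Q$ have weight $n+3$. Hence $Q(\varrho)\ne0$.

The vector $\omega_1$ has a unique lift $\tilde\omega$ to $\mathrm{Fil}^{k_1-1}D_{\rm cris}(\widetilde V)$. It has another lift $\omega^\sigma$, under the unique Frobenius-equivariant splitting. Up to sign, the logarithm in Theorem A is $\eta(\tilde\omega-\omega^\sigma)$. Since $Q(\sigma)$ kills $D_{\rm cris}(V_1)$, we obtain
$$Q(\varrho)\,\log_p(\kappa)(\omega_1\otimes\eta_2\otimes\eta_3)=\pm\,\eta\big(Q(\sigma)\tilde\omega\big).\tag{5.1}$$

### 5.1. An overconvergent primitive

Let $C^\bullet$ be the complex of overconvergent sections of $\mathcal V\otimes\Omega^\bullet(\log\partial Y)(-\partial Y)$ on the ordinary locus of a toroidal compactification of $Y$. We use three standard facts.

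**(R1)** The cohomology of $C^\bullet$ is finite-dimensional. Indeed, these cuspidal sheaves have no higher direct images on the minimal compactification [LS], whose ordinary locus is affine. So $C^\bullet$ computes rigid cohomology with compact support along the boundary. That cohomology is finite-dimensional, by the resolution through the boundary strata of the Kuga variety, as in [HLTT, §6].

**(R2)** The canonical subgroup overconverges (see [AIP]). It gives a lift $\sigma$ of Frobenius on $C^\bullet$, compatible with $\iota'$ and with $\mathsf T$. The normalized trace gives a map of complexes $\tau$ that commutes with $\mathsf T$ and satisfies $\tau\sigma=1$. On Fourier expansions, $\sigma^j\tau^j$ retains exactly the terms with $p^j\mid T$. On $\omega_F$ and its iterates, $\sigma$ agrees with the operator of §3.2.

**(R3)** Elements of $C^\bullet$ have bounded Fourier expansions, supported on positive definite $T$. At the cusp, $\mathcal H$ has a symplectic basis $e_2,e_3,e_2',e_3'$ in which
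$$\nabla=d+\mathsf N_2\frac{dq_2}{q_2}+\mathsf N_3\frac{dq_3}{q_3}+\mathsf N_0\frac{d\zeta}\zeta.$$
Here $\mathsf N_ie_i=e_i'$ for $i=2,3$, and $\mathsf N_0e_2=e_3'$, $\mathsf N_0e_3=e_2'$. All other basis vectors are killed [FC]. These operators commute, and they act on $\mathcal V$ as derivations. Restriction to $Z$ sets $\zeta=1$.

**Lemma 5.1.** *There is $G\in C^2$ with $\nabla G=Q(\sigma)\omega_F$ and $\tau^4G=0$.*

*Proof.* By (3.1) and the $q$-expansion principle, $\tau^4Q(\sigma)\omega_F=0$. The map $\tau$ is surjective on the finite-dimensional space $H^3(C^\bullet)$, hence bijective. So $Q(\sigma)\omega_F=\nabla G_0$ for some $G_0$. Take $G=(1-\sigma^4\tau^4)G_0$. ∎

### 5.2. The ordinary functional

Let $\ell$ be the functional on the fibre of $\mathcal V$ at the cusp that applies $\mathrm{pr}$ and takes the coefficient of $e_2^{r_2}e_3^{r_3}$. Then
$$\ell\circ\mathsf N_2=\ell\circ\mathsf N_3=0.\tag{5.2}$$
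Let $\gamma$ be an overconvergent logarithmic two-form on $Z^{\rm ord}$ with values in $\iota^*\mathcal V$, and let $\gamma(m_2,m_3)$ be its Fourier coefficients. Put $\ell^{\rm ord}(\gamma)=\mathcal P(\ell\circ\gamma)$.

**Lemma 5.2.** *This defines a functional on $H^2_{\rm rig}(Z^{\rm ord},\iota^*\mathcal V)$. It satisfies $\ell^{\rm ord}\circ\sigma=\varrho\,\ell^{\rm ord}$, and it restricts to $\eta\circ\lambda$ on the cohomology of $Z$.*

*Proof.* The finite sums defining $\mathcal P$ are uniformly bounded. By the Künneth formula, it is enough to treat one variable.

By [Co], every class in $H^1_{\rm rig}(Y_1(N)^{\rm ord},\mathrm{Sym}^{r_i}\mathcal H_i)$ is represented by an overconvergent modular form $g$ of weight $k_i$. The $e_i^{r_i}$-coefficient of an exact form is $q\frac d{dq}$ of a bounded series, so its limit is zero. The limit for $g$ is
$$\Big(1-\frac{\beta_i}{\alpha_i}\Big)\sum_mc_i(m)\,a_m(e_{\rm ord}g).$$

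The form $e_{\rm ord}g$ is classical. By (a), the functional sees only its $f_i$-isotypic part, on which $U_p=\alpha_i$. It is therefore a Frobenius eigenfunctional with eigenvalue $p^{k_i-1}/\alpha_i=\beta_i$.

If $g$ is $f_i$-isotypic of level $N$, then
$$e_{\rm ord}g=\frac{g(q)-\beta_ig(q^p)}{1-\beta_i/\alpha_i}.$$
So the functional agrees with $\eta_i\lambda_i$ on the Hodge filtration. Both vanish on the complementary unit root space and on the other isotypic parts. ∎

**Proposition 5.3.** *For every $G$ as in Lemma 5.1,*
$$\ell^{\rm ord}(\iota^*G)=\pm\,t!\,Q(\varrho)\,S(F,1).$$

*Proof.* Let $G_T,G_T',G_T''$ be the Fourier coefficients of $G$ along
$$\frac{dq_2}{q_2}\wedge\frac{dq_3}{q_3},\qquad\frac{dq_3}{q_3}\wedge\frac{d\zeta}\zeta,\qquad\frac{d\zeta}\zeta\wedge\frac{dq_2}{q_2}.$$
Let $a_Q(T)$ be the coefficients of $Q(\sigma)F$. By (R3),
$$(b+\mathsf N_0)G_T+(m_2+\mathsf N_2)G_T'+(m_3+\mathsf N_3)G_T''=a_Q(T)\otimes\mathbf e^{\otimes t}.\tag{5.3}$$

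In the limit defining $\mathcal P$, the integers $m_2$ and $m_3$ tend to zero $p$-adically. Terms with $p^4\mid b$ then vanish, because $\tau^4G=0$.

For the remaining terms, $(b+\mathsf N_0)^{-1}$ is uniformly bounded. Apply $\ell\circ(b+\mathsf N_0)^{-1}$ to (5.3). By (5.2),
$$\ell(G_T)=\ell\big((b+\mathsf N_0)^{-1}(a_Q(T)\otimes\mathbf e^{\otimes t})\big)+O(m_2)+O(m_3),$$
uniformly in $b$.

The contraction in $\mathrm{pr}$ sends $\mathbf e$, $\mathsf N_0\mathbf e$ and $\mathsf N_0^2\mathbf e$ to $0$, $\pm1$ and $0$. Moreover, $\ell$ kills every term in which $\mathsf N_0$ has acted on one of the first $r_0$ factors. So only $\mathsf N_0^t$ contributes to the geometric series for $(b+\mathsf N_0)^{-1}$. The main term is therefore $\pm\,t!\,b^{-t-1}a_Q^\flat(T)$, and
$$\ell^{\rm ord}(\iota^*G)=\pm\,t!\sum_{d\le3}S_d(Q(\sigma)F).$$

By (3.1), $S_d(Q(\sigma)F)=0$ for $d\ge4$. Thus the sum is the value at $X=1$ of the polynomial $S(Q(\sigma)F,X)$. By Proposition 3.3, that value is $Q(\varrho)S(F,1)$. ∎

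### 5.3. The proof of Theorem A

The three-form $\omega_F$ restricts to zero on $Z'$. So the pair $(\omega_F,0)$ defines a class in $\mathrm{Fil}^{k_1-1}H^3_{\rm dR}(Y,Z';\mathcal V)$, and this class gives $\tilde\omega$. By (4.1), $Q(\sigma)[(\omega_F,0)]=\partial\xi$ for some $\xi$. Then
$$\eta(Q(\sigma)\tilde\omega)=\eta\lambda(\mathrm{tr}\,\xi).$$

On the ordinary loci the lifts of Frobenius are compatible. There $\partial\xi$ is represented by $(\nabla G,0)$, which is cohomologous to $\pm(0,\iota'^*G)$. Consequently
$$\mathrm{tr}\,\xi\equiv\pm[\iota^*\mathsf TG]\pmod{\iota^*\mathsf T\,H^2_{\rm rig}(Y^{\rm ord},\mathcal V)}.\tag{5.4}$$

We claim that $\ell^{\rm ord}\circ\iota^*\mathsf T$ vanishes on $H^2_{\rm rig}(Y^{\rm ord},\mathcal V)$. It vanishes on the image of $H^2_{\rm rig}(Y,\mathcal V)$, by the choice of $\mathsf T$. So it factors through the cokernel.

That cokernel embeds in the rigid cohomology of $\mathscr A^n_{\mathbf F_p}$ in degree $n+3$, with support over the non-ordinary locus. Its weights are therefore at least $n+3$ [Ch]. But the functional has Frobenius eigenvalue $\varrho$, of weight $n+2$. This proves the claim.

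The form $\mathsf TG$ also satisfies the conditions of Lemma 5.1. Apply $\ell^{\rm ord}$ to (5.4), and use Lemma 5.2 and Propositions 5.3 and 3.3. We obtain
$$\eta(Q(\sigma)\tilde\omega)=\pm\,t!\,Q(\varrho)\,I^{\rm aux}\,I_p(\varphi_1,\varphi_2,\varphi_3).$$
Together with (5.1) and Lemma 4.1, this proves the first formula of Theorem A. The second follows from Proposition 2.2. ∎

## 6. Non-vanishing of the cycles

**Lemma 6.1.** *If $\nu\ge1$ and $J_0\ne0$, then $D$ is ramified exactly at $\Sigma\cup\{\infty\}$, the root number of $V$ is $-1$, and $\kappa\ne0$.*

*Proof.* Dividing $J_0$ by the class number makes it independent of $K$. After unitary normalization, it is then a non-zero trilinear form invariant under $D_q^\times$ for every $q\ne p$.

By Prasad's dichotomy [Pr], the local root number at $q\neq p$ is $-1$ exactly when $D_q$ is a division algebra. The local root numbers at $p$ and $\infty$ are $+1$. Since $D$ is definite, the global root number is $-1$. Finally, $I_p\ne0$ by Proposition 2.1, so Theorem A gives $\kappa\ne0$. ∎

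### 6.1. The proof of Theorem B

By Harris–Kudla [HK], there are a definite algebra $D$, split at $p$, and forms $\varphi_i$ with $I(\varphi_1,\varphi_2,\varphi_3)\neq0$. They can be taken spherical at $p$ [Pr]. By Propositions 2.1 and 2.2, $\Theta(\varphi_1,\varphi_2,\varphi_3)\ne0$.

Let $\mathbf I$ be the normal coefficient ring of the Hida family. We use Hida's control theorem ([Hi], [Hs, §4]). It extends a non-zero multiple of $\mu_1$ to an $\mathbf I$-adic eigenmeasure. The specialization at each $f$ is $\mu_\varphi$ for some $\varphi\in\mathcal A(f)$, possibly zero.

For $k\equiv k_1\pmod{2(p-1)}$, the exponent $\nu$ stays in one class modulo $p-1$. So (2.6) is interpolated by an element of $\mathbf I$. This element is non-zero, and hence has only finitely many arithmetic zeros. Proposition 2.2 and Lemma 6.1 prove (1).

For (2), let $V_i^+\subset V_i$ be the unramified line at $p$, and put $V_i^-=V_i/V_i^+$. Let $\mathrm{Fil}^{\rm bal}$ be the sum of the tensor products with at least two factors $V_i^+$, twisted as in $V$. Form the Selmer complex over $\mathbf I$ with this local condition at $p$ [Ne]. Its cohomology modules $\widetilde H^i$ are finitely generated.

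After localization at an arithmetic prime $\mathfrak p$, there is an exact sequence
$$0\to\widetilde H^1/\mathfrak p\to\widetilde H^1(V_{\mathfrak p})\to\widetilde H^2[\mathfrak p]\to0.$$
At $f_1$ the middle term is $H^1_f(\mathbf Q,V)=0$, because the weights are balanced and purity excludes exceptional eigenvalues. Thus $\widetilde H^1$ is torsion. The same sequence then shows that $\widetilde H^1(V_{(f)})=0$ for all but finitely many $f$.

For unbalanced $f$, the Bloch–Kato condition at $p$ is given by $V_f^+\otimes V_2\otimes V_3(c)$, where $c$ now denotes the centre for $(f,f_2,f_3)$. So there is a map
$$H^1_f(\mathbf Q,V_{(f)})\to H^1\big(\mathbf Q_p,\ V_f^+\otimes V_2^-\otimes V_3^-(c)\big).$$
A class in its kernel satisfies the balanced condition, and hence is zero. The target has dimension one, by purity. Now (2) follows from (1). ∎

### 6.2. The proof of Theorem C

Let $D$ be ramified at $\infty$ and at the given prime. Choose $\varphi_2,\varphi_3$ that are non-zero at $1$, and fix a level $K$ for both. By (2.4), the measures $\mu_2(1)$ and $\mu_3(1)$ are non-zero.

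By (2.3), their supports in $\mathbf P^1(\mathbf Q_p)$ are stable under the $p$-arithmetic group $D^\times\cap K^p\mathrm{GL}_2(\mathbf Q_p)$. That group has no fixed point on $\mathbf P^1(\mathbf Q_p)$. So the two measures are non-zero on two disjoint discs.

At the vertex $x$ where these discs separate, $\mu_2(x)\otimes\mu_3(x)$ has a non-zero restriction $\mathbf m$ to the set of bases of $\Lambda_x$. Identify this set with $\mathrm{GL}_2(\mathbf Z_p)$. The regular functions of bidegree $(r_2,r_3)$ are dense among the continuous ones. By the Peter–Weyl decomposition, they form the direct sum of the spaces
$$\{\mathsf k(a;u_2,u_3):a\in\mathrm{Sym}^{r_2+r_3+2\nu}L^2\},\qquad\nu\ge-\min(r_2,r_3).$$

Suppose that $\mathbf m$ kills all but finitely many of these spaces. Then it is killed by a power of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)-1$.

On the other hand, let the upper unipotent group act on $\mathrm{GL}_2(\mathbf Z_p)$ on the left and the diagonal torus on the right. This joint action is free, so it has a continuous section. The space of our functionals is thus a space of bounded measures on $\mathbf Z_p\times C$, with $C$ profinite. Such a space is torsion-free over $\mathbf Z_p[[\mathbf Z_p]]$. This contradicts $\mathbf m\neq0$.

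Hence, for infinitely many $\nu\ge1$, the functional $\varphi_1\mapsto J_0$ is non-zero on the forms of degree $r_2+r_3+2\nu$ and level $K$. It is then non-zero on $\mathcal A(f_1)$ for some newform $f_1$, whose level divides an integer depending only on $K$. Lemma 6.1 completes the proof. ∎
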